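\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Null}{\operatorname{Null}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Curvature inequalities which characterize a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that every closed connected manifold $M$ of dimension $m\ge12$ is characterized, up to coverings, by one strict pointwise inequality: there is a homogeneous scalar polynomial $Q$ in the curvature tensor such that a connected $m$-manifold admits a complete metric with $Q>0$ if and only if it covers $M$. We derive this from a pointwise pinching theorem in which the model is a generic metric on $M$. We also show that a generic metric is determined by the set of values of its curvature tensor, and that no algorithm decides the topological consequences of a curvature inequality.
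\end{abstract}

\maketitle

\section{Introduction and outline of paper}
One of the oldest problems in Riemannian geometry is to decide how much of a manifold can be recovered from algebraic conditions imposed on its curvature at each point. The sphere theorems \cite{BS09,R51,R82} show that for some very special manifolds the answer is everything, up to coverings. We shall show that in high dimensions the same is true for every closed manifold.

\subsection{Curvature identities and curvature inequalities}
Following Gilkey, Park, and Sekigawa \cite{GPS11}, let $\mathcal{I}_{m,n}$ denote the space of scalar invariants of $m$-dimensional Riemannian metrics which have weight $n$ in the derivatives of the metric. Those authors studied the relations among such invariants, and among their symmetric $2$-tensor analogues, which hold for \emph{all} metrics of a given dimension; the first scalar relation is the vanishing of a Pfaffian. We consider the opposite extreme, namely conditions which can be satisfied on as few manifolds as possible. A local condition which holds on $M$ holds on every covering of $M$. Our first result is that nothing else need be allowed.

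We say that $Q\in\mathcal{I}_{m,n}$ is \emph{algebraic} if it is an integer linear combination of complete contractions of $R\otimes\dots\otimes R$. Thus no covariant derivative of the curvature tensor $R$ appears. The scalar curvature and the Pfaffians are examples. Manifolds are smooth, connected, and without boundary.

\begin{theorem}\label{thm-1.1}
Let $M$ be a closed manifold of dimension $m\ge12$. There exist $n$ and an algebraic invariant $Q\in\mathcal{I}_{m,n}$ such that the following assertions are equivalent for any $m$-dimensional manifold $N$:
\begin{enumerate}
\item $N$ admits a complete Riemannian metric with $Q>0$ at every point.
\item $N$ is diffeomorphic to a covering space of $M$.
\end{enumerate}
\end{theorem}

If $M$ is simply connected, for instance an exotic sphere, then $M$ is the only manifold with a complete metric satisfying $Q>0$. The set $\{Q>0\}$ is an open invariant cone of curvature tensors. It is not convex, and its behavior is opposite to that of the surgery stable cones of Hoelzel \cite{H13}.

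\subsection{Regular metrics}
Let $V=\R^m$ with $m\ge2$, and let $\A\subset\otimes^4V^*$ be the space of algebraic curvature tensors. We regard $R\in\A$ as a $2$-form in its first two arguments, so that $\xi\wedge R$ is defined for $\xi\in V^*$. For $T=(T_1,\dots,T_m)\in V^*\otimes\A$, set
$$b(T):=\sum_i e^i\wedge T_i\quad\text{and}\quad\A^1:=\ker b\,.$$
The second Bianchi identity states that $\nabla R\in\A^1$. An element $X\in\mathfrak{so}(m)$ acts by $(X\cdot R)(x,y,z,w)=-R(Xx,y,z,w)-\dots-R(x,y,z,Xw)$.

Let $(M,g)$ be closed and let $\pi:\F\rightarrow M$ be its orthonormal frame bundle. The components of the curvature tensor and of its covariant derivative define maps $R_g:\F\rightarrow\A$ and $S_g:\F\rightarrow\A^1$. We say that $g$ is \emph{regular} if:
\begin{enumerate}
\item[(R1)] $R_g$ never vanishes, and $R_g(e')\in\R\cdot R_g(e)$ only if $e'=\pm e$.
\item[(R2)] Let $(R,S)=(R_g(e),S_g(e))$ for some $e\in\F$. Let $A_{ij}\in\R$, $X_i\in\mathfrak{so}(m)$, and $\beta_i\in\R$. If
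\begin{equation}\label{eqn-1.a}
T_i:=\sum_jA_{ij}S_j+X_i\cdot R+\beta_iR
\end{equation}
satisfies $b(T)=0$, then $A$ is a multiple of the identity, $X=0$, and $\beta=0$.
\end{enumerate}

\begin{theorem}\label{thm-1.2}
Let $M$ be a closed manifold of dimension $m\ge12$. The regular metrics on $M$ form an open and dense set in the $C^\infty$ topology.
\end{theorem}

The hypothesis $m\ge12$ enters only through Theorem \ref{thm-1.2}, and we do not claim that it is optimal. We shall work with the two sets
$$\Z:=\{cR_g(e):0\ne c\in\R,\ e\in\F\}\quad\text{and}\quad\Sigma:=\{Z\in\Z:|Z|=1\}\,.$$
They record which curvature tensors occur on $M$, up to a factor, but not where they occur.

\subsection{Determination of the metric by the curvature}
Kulkarni \cite{K70} and Yau \cite{Y74} gave conditions under which a diffeomorphism preserving sectional curvature is an isometry. There the diffeomorphism is given, and the curvature tensors are compared through its differential. If one knows only the values of the curvature tensor, then the metric need not be determined; the inhomogeneous isoparametric hypersurfaces of \cite{FKM81} provide examples. Tricerri and Vanhecke \cite{TV86} showed that it is determined in the case of an irreducible symmetric space. We have:

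\begin{theorem}\label{thm-1.3}
Let $g$ be regular and let $(N,h)$ be an $m$-dimensional Riemannian manifold, not necessarily complete, whose curvature tensor takes values in $\Z$. Then there are a map $f:N\rightarrow M$ and a constant $c>0$ such that $f^*g=c^2h$.
\end{theorem}

\subsection{Pointwise pinching}
We say that an $m$-dimensional Riemannian manifold $(N,h)$ is \emph{$\varepsilon$-pinched}, relative to $g$, if at every point
$$R_h\ne0\quad\text{and}\quad\dist(R_h/|R_h|,\Sigma)\le\varepsilon\,.$$
The following is our main result; Theorem \ref{thm-1.1} will be derived from it.

\begin{theorem}\label{thm-1.4}
Let $g$ be a regular metric on a closed manifold $M$ and let $\delta>0$. There exists $\varepsilon>0$ such that if $(N,h)$ is complete and $\varepsilon$-pinched, then there is a smooth covering map $f:N\rightarrow M$ satisfying $|df(v)|\le(1+\delta)|df(w)|$ for all unit vectors $v,w$ based at the same point.
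\end{theorem}

Nothing is assumed about the size of $R_h$, its derivatives, the diameter, or the injectivity radius. For the round sphere, pointwise pinching theorems are due to Ruh \cite{R82} and, with the sharp constant, to Brendle and Schoen \cite{BS09}; see Chen and Zhu \cite{CZ00} for complete manifolds. Symmetric and locally homogeneous models have been treated by Cheeger \cite{C69}, Min-Oo and Ruh \cite{MR79}, Yamaguchi \cite{Y84}, and Katsuda \cite{K89}, under hypotheses which involve parallel transport, an auxiliary connection, or covariant derivatives. We know of no earlier theorem of the present kind for a model which is not locally homogeneous. Some hypothesis on the model is needed: by Gromov and Thurston \cite{GT87}, a manifold of almost constant negative curvature need not admit a hyperbolic metric.

\subsection{Undecidability}
Whether a given invariant vanishes universally can be settled by a finite computation. The consequences of an inequality cannot:

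\begin{theorem}\label{thm-1.5}
Fix $m\ge12$. Let $\mathcal{T}$ be the set of algebraic invariants $Q$ such that every closed $m$-dimensional Riemannian manifold with $Q>0$ has infinite fundamental group. Then $\mathcal{T}$ is not recursively enumerable. In particular, no algorithm decides membership in $\mathcal{T}$.
\end{theorem}

\subsection{Outline of the paper}
In Section \ref{sect-2}, we establish Theorem \ref{thm-1.2} by a dimension count based on the nullity spaces of curvature tensors. In Section \ref{sect-3}, we prove Theorem \ref{thm-1.3}. The idea that the Bianchi identity determines a generic connection from its curvature comes from gauge theory; see Mostow and Shnider \cite{MS83}.

The difficulty in Theorem \ref{thm-1.4} is that the curvature of $h$ might oscillate among the different values permitted to it. In Section \ref{sect-4}, we show that small mean oscillation improves on smaller balls. This use of BMO goes back to John \cite{J61}; see \cite{B26,I21,LLP22} for related recent work on elliptic systems and differential inclusions. In Section \ref{sect-5}, we propagate the smallness from infinitesimal scales up to the curvature scale, by a blow-up argument in the manner of Anderson \cite{A90}, and we construct the covering. In Section \ref{sect-6}, we prove Theorem \ref{thm-1.1} and Theorem \ref{thm-1.5}. We refer to \cite{GT01} for the standard elliptic estimates that are used.

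\section{Regular metrics}\label{sect-2}

\subsection{The cone of curvature values}
\begin{lemma}\label{lem-2.1}
Let $g$ be regular.
\begin{enumerate}
\item $\Sigma$ is a compact submanifold of the unit sphere of $\A$, and $(c,e)\mapsto cR_g(e)$ is a smooth double covering $(\R\setminus\{0\})\times\F\rightarrow\Z$.
\item If $Z\in\Sigma$, if $0\ne W\in T_Z\Z$, and if $0\ne\xi\in V^*$, then $\xi\wedge W\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ and $\omega$ be the canonical form and the connection form on $\F$. Then
\begin{equation}\label{eqn-2.a}
dR_g=\sum_j\theta^jS_j-\omega\cdot R_g\,.
\end{equation}
Up to non-zero factors, the differential of the map in Assertion (1) is therefore $(v,X,\beta)\mapsto W:=\sum_jv_jS_j+X\cdot R+\beta R$. Suppose that $\xi\wedge W=0$ for some $\xi\ne0$. We apply (R2) to $T=\xi\otimes W$. The matrix $(\xi_iv_j)$ has rank at most one, so $(v,X,\beta)=0$. This shows that the map is an immersion, and it yields Assertion (2). Assertion (1) now follows from (R1) and the compactness of $\F$.
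\end{proof}

\subsection{Nullity spaces}
The space of algebraic curvature tensors in dimension $n$ has dimension $\nu(n):=n^2(n^2-1)/12$. Set
$$\sigma(n):=\nu(n)-\nu(n-1)=\tfrac16n(n-1)(2n-1)\,.$$
Let $\Null(R):=\{x\in V:R(x,\cdot,\cdot,\cdot)=0\}$. Given linear maps $X:V\rightarrow\mathfrak{so}(m)$ and $\beta:V\rightarrow\R$, let $\mathfrak{K}(X,\beta)$ be the linear space of all $R\in\A$ for which $T_x:=X_x\cdot R+\beta(x)R$ satisfies $b(T)=0$.

\begin{lemma}\label{lem-2.2}
\ \begin{enumerate}
\item Let $\mathfrak{K}\subset\A$ be a linear subspace and let $v_1,\dots,v_m$ be a basis of $V$. Call an index $j$ \emph{forced} if every $R\in\mathfrak{K}$ with $v_1,\dots,v_{j-1}\in\Null(R)$ also has $v_j\in\Null(R)$. Then
$$\operatorname{codim}\mathfrak{K}\ge\sum_{j\text{ forced}}\sigma(m-j+1)\,.$$
\item If $R\in\mathfrak{K}(X,\beta)$ and $x,y\in\Null(R)$, then $X_xy\in\Null(R)$.
\item If $0\ne\xi\in V^*$, then $\dim\{R\in\A:\xi\wedge R=0\}\le\binom m2$.
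\end{enumerate}
\end{lemma}

\begin{proof}
Let $\A_j$ consist of the tensors with $v_1,\dots,v_j$ in their nullity space. These are the curvature tensors on a quotient of $V$, so $\dim\A_j=\nu(m-j)$. The space $(\mathfrak{K}\cap\A_{j-1})/(\mathfrak{K}\cap\A_j)$ has dimension at most $\sigma(m-j+1)$, and it vanishes if $j$ is forced. Assertion (1) follows by summing over $j$.

To prove Assertion (2), consider the identity
$$T_x(u,v,y,w)+T_u(v,x,y,w)+T_v(x,u,y,w)=0\,.$$
When it is expanded, every term has $x$ or $y$ as an argument of $R$, except for the term $-R(u,v,X_xy,w)$. Hence this term vanishes too.

If $e^1\wedge R=0$, then $R_{ijkl}=0$ whenever $i,j>1$. So $R$ is determined by the symmetric matrix $(R_{1i1j})_{i,j>1}$. This proves Assertion (3).
\end{proof}

\subsection{The dimension count}
All the sets which we consider here are real semi-algebraic. We use the following observation. Suppose that a linear system depends linearly on a non-zero parameter which ranges over a cone of dimension at most $p$, and suppose that each system has rank at least $\rho$. Then the union of the solution spaces has codimension at least $\rho-p+1$. This is greater than $m$ provided that $\rho-p-m\ge0$.

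\begin{lemma}\label{lem-2.3}
Let $m\ge12$. The union of the spaces $\mathfrak{K}(X,\beta)$ with $(X,\beta)\ne0$ has codimension greater than $m$ in $\A$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-2.2} (2), if $v_1=x$ and $v_j=X_xv_{j-1}$, then $j$ is forced. We divide the parameters into five classes.

\smallbreak\noindent\emph{Class 1: $X=0$.} We take $p=m$. By Lemma \ref{lem-2.2} (3), we may take $\rho=\nu(m)-\binom m2$.

\smallbreak\noindent\emph{Class 2: $X\ne0$ and $X_xx=0$ for all $x$.} Then $\langle X_xy,z\rangle$ is a $3$-form, so we take $p=\binom m3+m$. If $X_xy\ne0$, then $x,y,X_xy$ are linearly independent. A basis which begins with these vectors has $3$ forced. We take $\rho=\sigma(m-2)$.

\smallbreak In the remaining classes, $X_xx\ne0$ on an open dense set of $x$. For such an $x$, let $U:=\operatorname{Span}\{x,X_xx,X_x^2x,\dots\}$. Then $\dim U\ge2$, and $U^\perp$ is invariant under $X_x$. We begin our basis with the basis $x,X_xx,\dots$ of $U$, and we continue with similar bases of mutually orthogonal cyclic subspaces of $U^\perp$. In each such block, every index except the first is forced.

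\smallbreak\noindent\emph{Class 3: every $X_x$ has rank at most $2$.} The skew matrices of rank at most $2$ form a set of dimension $2m-3$, so we take $p=m(2m-2)$. The index $2$ is forced, and we take $\rho=\sigma(m-1)$.

\smallbreak\noindent\emph{Class 4: some $X_x$ has rank at least $4$, and every $X_x$ has at most $5$ distinct complex eigenvalues.} The eigenvalues of such a matrix lie in a set $\{0,\pm\sqrt{-1}\mu_1,\pm\sqrt{-1}\mu_2\}$. Its centralizer in $O(m)$ is $U(a)\times U(b)\times O(c)$ with $2a+2b+c=m$. For integers we have $a^2\ge5a-6$ and $c(c-1)\ge5c-9$. Thus the centralizer has dimension
$$a^2+b^2+\tfrac12c(c-1)\ge\tfrac12(5m-33)>13\,.$$
Allowing for $\mu_1$ and $\mu_2$, these matrices form a set of codimension at least $12$ in $\mathfrak{so}(m)$. We may therefore take $p=m\{\binom m2-11\}$.

Choose $x$ with $X_xx\ne0$ and $\operatorname{rank}X_x\ge4$. If $\dim U\ge4$, then $2,3,4$ are forced. If $\dim U\le3$, then $U^\perp$ contains an invariant plane on which $X_x\ne0$. Thus if $\dim U=3$, we can arrange that $2,3,5$ are forced. If $\dim U=2$ and $U^\perp$ contains two orthogonal such planes, we can arrange that $2,4,6$ are forced. Otherwise $U^\perp$ meets $\ker X_x$, so it contains a $3$-dimensional cyclic subspace, and we can arrange that $2,4,5$ are forced. As $\sigma$ is increasing, we may take $\rho=\sigma(m-1)+\sigma(m-3)+\sigma(m-5)$.

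\smallbreak\noindent\emph{Class 5: some $X_x$ has at least $6$ distinct eigenvalues.} We take $p=m\{\binom m2+1\}$, the dimension of the whole parameter space. Choose such an $x$ with $X_xx\ne0$. The largest dimension of a cyclic subspace of a skew operator is the number of its distinct eigenvalues. So there is a cyclic subspace $U'\subset U^\perp$ with $\dim U+\dim U'\ge6$. Then $2$ is forced, and so are at least three of $3,4,5,6$. We take $\rho=\sigma(m-1)+\sigma(m-3)+\sigma(m-4)+\sigma(m-5)$.

\smallbreak For $m=12$ the numbers are:
$$\begin{array}{l|rrrrr}
\text{Class}&1&2&3&4&5\\ \hline
\rho&1650&285&385&680&820\\
p&12&232&264&660&804\\
\rho-p-m&1626&41&109&8&4
\end{array}$$
In each class, $\rho-p-m$ is a polynomial in $t=m-12$ with positive coefficients. For example, in Class 4 it is $\frac12(16+61t+16t^2+t^3)$, and in Class 5 it is $\frac16(24+448t+93t^2+5t^3)$. The lemma follows.
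\end{proof}

\begin{lemma}\label{lem-2.4}
Let $m\ge12$.
\begin{enumerate}
\item The pairs $(R,S)$ for which the implication in {\rm(R2)} fails have codimension greater than $m$ in $\A\times\A^1$.
\item The tensors $R$ with $\Theta\cdot R=\pm R$ for some $\Theta\in O(m)\setminus\{\pm1\}$ have codimension greater than $m$ in $\A$.
\item The pairs $(R,R')$ with $R'\in\R\cdot O(m)\cdot R$ have codimension greater than $2m$ in $\A\times\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $b(S)=0$, the equation $b(T)=0$ for the tensor of Equation (\ref{eqn-1.a}) depends on $A$ only modulo the identity. If $A$ is scalar, then Lemma \ref{lem-2.3} applies.

Suppose that $A$ is not scalar. The rank of $S\mapsto b(AS)$ is lower semi-continuous in $A$. It is unchanged if $A$ is rescaled or is conjugated by an element of $GL(V)$. We conjugate so that $A_{12}\ne0$. We then conjugate by $\operatorname{diag}(s,s^{-1},1,\dots,1)$, divide by $s^2$, and let $s\rightarrow\infty$. Only the entry $A_{12}$ survives. So the rank is at least that of $S\mapsto e^1\wedge S_2$.

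The tensors $W=(\xi\wedge\zeta)\otimes(\xi\wedge\zeta)$ with $\xi_2\ne0$ span $\A$, because a tensor orthogonal to all of them has vanishing sectional curvature. Since $\xi\otimes W\in\A^1$, the map $S\mapsto S_2$ is onto $\A$. By Lemma \ref{lem-2.2} (3), we may take
$$\textstyle\rho=\nu(m)-\binom m2\quad\text{and}\quad p=m^2-1+m\{\binom m2+1\}\,.$$
Then $\rho-p-m$ is a polynomial in $m-12$ with positive coefficients and constant term $691$. This proves Assertion (1).

If $\Theta\cdot R=\pm R$, then $\Theta$ preserves $\Null(R)$. As $\Theta\ne\pm1$, there is a basis which begins with $x,\Theta x$, and the index $2$ is then forced. The codimension in Assertion (2) is thus at least $\sigma(m-1)-\binom m2>m$. The codimension in Assertion (3) is at least $\nu(m)-\binom m2-1>2m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-1.2}}
Fix local coordinates and apply the Gram--Schmidt process to the coordinate frame. If the lower order derivatives of the metric are held fixed, then $R$ is a surjective affine function of the second derivatives, and $\nabla R$ is a surjective affine function of the third derivatives (see \cite[Lemma 3.1]{DFGG04}). Hence $(R,\nabla R)$ is a submersion from the space of $3$-jets to $\A\times\A^1$.

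Each set in Lemma \ref{lem-2.4} is a finite union of submanifolds. By the multijet transversality theorem \cite[Chapter II]{GG73}, for a dense set of metrics the first two sets are avoided at every point, and the third is avoided at every pair of distinct points. The second set contains $R=0$. Such metrics are regular.

Condition (R2) states that a linear map, whose kernel always contains a certain line, has no larger kernel. This is an open condition. By Lemma \ref{lem-2.1}, a regular metric defines an embedding of the compact manifold $\F/\{\pm1\}$ in the projective space of $\A$. Embeddings form an open set, so (R1) also holds for nearby metrics.\hfill\qed

\section{Metrics with curvature in the cone}\label{sect-3}
From now until the end of Section \ref{sect-5}, we fix a regular metric $g$. We set $p:=2m$ and $\alpha:=\frac14$, so that $W^{2,p}$ embeds compactly in $C^{1,\alpha}$. Let $B_s(x)$ be the open Euclidean ball, let $B_s:=B_s(0)$, and let $B:=B_1$. We need the following lemma in low regularity, and also in a linearized form, which is the case $a=0$.

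\begin{lemma}\label{lem-3.1}
Let $k$ be a metric on $B$ of class $W^{2,p}_{\rm loc}$, with an orthonormal frame of the same class. Let $G:B\rightarrow\Z$ be continuous and of class $W^{1,2}_{\rm loc}$; use the frame to regard $G$ as a tensor field. Suppose that $b(\nabla G)=0$ and that the curvature tensor of $k$ is $aG$, where $a\ge0$ is constant.
\begin{enumerate}
\item If $a=0$, then $\nabla G=0$.
\item If $a>0$, then $G=\mu R_g\circ\Phi$, where $\mu>0$ is constant and $\Phi:B\rightarrow\F$ is continuous. The map $f:=\pi\circ\Phi$ is of class $C^1$ and satisfies $f^*g=a\mu k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem-2.1} (1), we have $G=\mu R_g\circ\Phi$, where $\mu\ne0$ and $\Phi$ are continuous and of class $W^{1,2}_{\rm loc}$. Let $\theta_k$ and $\omega_k$ be the coframe and the connection form of $k$. Equation (\ref{eqn-2.a}) yields
$$\nabla G=dG+\omega_k\cdot G=\mu\Big\{\sum_j(\Phi^*\theta^j)S_j+(\omega_k-\Phi^*\omega)\cdot R_g+\mu^{-1}d\mu\,R_g\Big\}\,.$$
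We apply (R2) almost everywhere to see that
$$d\mu=0,\qquad\Phi^*\omega=\omega_k,\qquad\Phi^*\theta=c\,\theta_k\quad\text{with}\quad c\in L^2_{\rm loc}\,.$$
Mollification shows that pull-back by a continuous $W^{1,2}$ map commutes with $d$ on smooth $1$-forms. The structure equation $d\theta=-\omega\wedge\theta$ therefore gives $d(c\,\theta_k)=c\,d\theta_k$. Thus $dc\wedge\theta_k^i=0$ for all $i$; this makes sense as $\theta_k$ is $C^1$. Consequently $c$ is constant. Pulling back $d\omega+\omega\wedge\omega$ now gives $aG=c^2R_g\circ\Phi$, so $a\mu=c^2$.

If $a=0$, then $c=0$ and hence $\nabla G=0$. If $a>0$, then $c\ne0$ and $\mu>0$. The differential of $f$ maps the given frame to $c$ times the frame $\Phi$. It is therefore continuous, and $f^*g=c^2k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-1.3}}
By (R1), for each $y\in N$ there is a unique point $f(y)\in M$ at which the curvature tensor of $g$ is a multiple of $R_h(y)$ in suitable frames. Lemma \ref{lem-3.1} with $a=1$ shows that $f^*g=c^2h$, where $c>0$ is locally constant and hence constant.\hfill\qed

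\section{The mean oscillation of the curvature}\label{sect-4}

\subsection{Admissible metrics}
The letter $C$ will denote constants which depend only on $(M,g)$. The constant $\eta>0$ will be required to be small a finite number of times; it also depends only on $(M,g)$. We assume that $\varepsilon\le1$.

Let $k_0$ be the Euclidean metric and let $k$ be a smooth metric on $B$ with nowhere vanishing curvature. Let $G:B\rightarrow\A$ give the components of the curvature in the orthonormal frame obtained by applying $k^{-1/2}$ to the coordinate frame. Set
$$u:=(\log|G|,G/|G|)\in\R\times\A\,.$$
If $D$ is a ball, let $u_D$ be the mean of $u$ over $D$. The \emph{mean oscillation} of $u$ on $D$ is the mean of $|u-u_D|$. Let $[u]_D$ be the supremum of the mean oscillations on the balls $D'\subset D$. The John--Nirenberg inequality \cite{JN61} states that
$$\operatorname{vol}\{x\in D:|u-u_D|>\tau\}\le C\exp\big(-\tau/(C[u]_D)\big)\operatorname{vol}(D)\,.$$
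We say that $k$ is \emph{admissible} if the coordinate functions are $k$-harmonic and if
$$\|k-k_0\|_{C^1(B)}\le\eta\quad\text{and}\quad[u]_B\le\eta\,.$$
The \emph{amplitude} of $k$ is $a:=\exp\{(\log|G|)_B\}$. For small $\eta$, the inequalities of Jensen and of John--Nirenberg show that
\begin{equation}\label{eqn-4.a}
a\le C\|G\|_{L^p(B_{1/8})}\quad\text{and}\quad\|G\|_{L^{2p}(B)}\le Ca\,.
\end{equation}
The coordinate components of the curvature are $KG$, where $K(x)\in GL(\A)$ is induced by $k(x)^{1/2}$. We regard $KG$ as a vector valued $2$-form. The second Bianchi identity expresses $d(KG)$ bilinearly in terms of $KG$ and the Christoffel symbols. Thus
\begin{equation}\label{eqn-4.b}
|K-1|+|\partial K|\le C\eta\quad\text{and}\quad|d(KG)|\le C\eta|G|\,.
\end{equation}

For $Z\in\Sigma$, let $\Pi_Z$ be orthogonal projection on $(T_Z\Z)^\perp$. By Lemma \ref{lem-2.1} (2), the map $W\mapsto(\Pi_ZW,\xi\wedge W)$ is injective for $|\xi|=1$. It has a left inverse which is smooth in $(Z,\xi)$. Consequently, any compactly supported $\A$-valued function $w$ satisfies
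\begin{equation}\label{eqn-4.c}
w=\mathcal{M}_0(\Pi_Zw)+\mathcal{M}_1(dw)\,,
\end{equation}
where $\mathcal{M}_0$ and $\mathcal{M}_1$ are Fourier multipliers which are homogeneous of degrees $0$ and $-1$. The operator $\mathcal{M}_0$ is bounded on $L^2$. The operator $\mathcal{M}_1$ is convolution with a kernel which is homogeneous of degree $1-m$ and smooth away from the origin. All bounds are uniform in $Z$. Plancherel's theorem also gives
\begin{equation}\label{eqn-4.d}
\|w\|_{L^2}\le C\{\|\Pi_Zw\|_{L^2}+\|dw\|_{H^{-1}}+\|w\|_{H^{-1}}\}\,.
\end{equation}

\subsection{Decay of the oscillation}
\begin{lemma}\label{lem-4.1}
If $\eta$ is small, then there exists $\gamma\in(0,1)$ such that every admissible $\varepsilon$-pinched metric satisfies
$$[u]_{B_s(x)}\le C\{(s/s_0)^\gamma+\varepsilon\}\quad\text{whenever}\quad s\le s_0\quad\text{and}\quad B_{s_0}(x)\subset B\,.$$
\end{lemma}

\begin{proof}
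Let $D\subset B$ be a ball of radius $s$ and let $E:=[u]_D\le\eta$. We rescale the independent variable so that $D$ becomes the unit ball. The bounds on $\partial K$ and on $d(KG)$ in Equation (\ref{eqn-4.b}) then gain a factor of $s$. Choose $x_0\in D$ with $|u(x_0)-u_D|\le E$, and multiply $G$ by a positive constant so that $|G(x_0)|=1$. Choose $Z\in\Sigma$ with $|G(x_0)-Z|\le\varepsilon$. Set $t:=|u-u(x_0)|$. By the John--Nirenberg inequality,
$$\|t^je^t\|_{L^2(D)}\le CE^j\quad\text{for}\quad j=0,1,2\,.$$

Let $w:=G-G(x_0)$, and let $L$ be the differential at $G(x_0)$ of the map $G\mapsto u$. We have the pointwise estimates
$$|w|\le Cte^t,\qquad|u-u(x_0)-Lw|\le Ct^2e^t,\qquad|\Pi_Zw|\le C(t^2+\varepsilon)e^t\,.$$
The first two follow from Taylor's formula if $t\le1$ and are immediate if $t\ge1$. For the third, note that $G/|G|$ is within $\varepsilon$ of some $Z'\in\Sigma$ with $|Z'-Z|\le t+2\varepsilon$. Since $\Pi_Z$ annihilates $Z$ and $T_Z\Sigma$, we have $|\Pi_ZZ'|\le C|Z'-Z|^2$.

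Set $v:=KG-K(x_0)G(x_0)$. Then $|v-w|\le C\eta(|w|+s)$ and $|dv|\le C\eta se^t$. Let $H:=\eta E+\varepsilon+s$. Since $E^2\le\eta E$, we obtain the following bounds in $L^2(D)$:
$$\|v\|\le C(E+s)\quad\text{and}\quad\|\Pi_Zv\|+\|dv\|+\|u-u(x_0)-Lv\|\le CH\,.$$
Let $\chi\in C_0^\infty(D)$ be equal to $1$ on $B_{1/2}$. We apply Equation (\ref{eqn-4.c}) to $\chi v$. On $B_{1/4}$, this gives $v=v'+v''$ where
$$v':=\mathcal{M}_0(\chi\Pi_Zv)+\mathcal{M}_1(\chi\,dv)\quad\text{and}\quad v'':=\mathcal{M}_1(d\chi\wedge v)\,.$$
We have $\|v'\|_{L^2(B_{1/4})}\le CH$. As $d\chi$ vanishes on $B_{1/2}$, we have $|\partial v''|\le C(E+s)$ on $B_{1/4}$. So for $\lambda\le\frac14$, the mean oscillation of $u$ on $B_\lambda$ is at most $C\lambda E+C\lambda^{-m/2}H$. We choose first $\lambda$ and then $\eta$ so that this is at most $\frac12E+C(\varepsilon+s)$.

We return to the original variable. If $B_{s'}(x')\subset B_{\lambda s/2}(x)$, then $B_{s'/\lambda}(x')\subset B_s(x)$. Applying the estimate above to all such balls shows that
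$$[u]_{B_{\lambda s/2}(x)}\le\tfrac12[u]_{B_s(x)}+C(\varepsilon+s)\,.$$
The lemma follows by iteration.
\end{proof}

\subsection{Limits of admissible metrics}
\begin{lemma}\label{lem-4.2}
Let $k_j$ be admissible $\varepsilon_j$-pinched metrics with amplitudes $a_j\le1$, where $\varepsilon_j\rightarrow0$. After passing to a subsequence:
\begin{enumerate}
\item $a_j\rightarrow a$, and $k_j\rightarrow k$ in $C^{1,\alpha}_{\rm loc}(B)$.
\item $u_j-(\log a_j,0)$ converges in $L^1_{\rm loc}$ and almost everywhere, and $G_j/a_j\rightarrow G$ in $L^p_{\rm loc}$.
\item $(k,G,a)$ satisfies the hypotheses of Lemma \ref{lem-3.1}. If $a=0$, then $k$ is smooth and flat, $G$ is parallel, and $|G|=1$. If $a>0$, then $C^{-1}\le\mu\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In harmonic coordinates, $k^{rs}\partial_r\partial_sk$ is $-2$ times the Ricci tensor plus terms which are quadratic in $\partial k$. By Equation (\ref{eqn-4.a}), the $k_j$ are therefore bounded in $W^{2,p}_{\rm loc}$. This proves Assertion (1). It also shows that the curvature tensors converge weakly to that of $k$.

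The functions $u_j-(\log a_j,0)$ are bounded in $L^2(B)$. By Lemma \ref{lem-4.1}, on a compact set they differ in $L^1$ from their averages over balls of radius $s$ by $O(s^\gamma+\varepsilon_j)$. For fixed $s$ these averages form a precompact sequence. So a subsequence converges in $L^1_{\rm loc}$ and almost everywhere. The $L^{2p}$ bound of Equation (\ref{eqn-4.a}) completes the proof of Assertion (2).

The limit takes values in $\R\times\Sigma$, and locally its mean oscillation on balls of radius $s$ is $O(s^\gamma)$. By Campanato's criterion it is continuous. Thus $G$ is a continuous map to $\Z$, the curvature of $k$ is $aG$, and the Bianchi identity for $G$ holds in the sense of distributions. In particular, $v:=KG$ and $dv$ are locally bounded.

We must show that $G\in W^{1,2}_{\rm loc}$. Fix $x_0$ and let $Z:=G(x_0)/|G(x_0)|$. Since $\Z$ is a submanifold, we have $|\Pi_Z(G(x)-G(x'))|\le\eta|G(x)-G(x')|$ for $x,x'$ near $x_0$. Set $v_z(x):=v(x+z)-v(x)$. Near $x_0$, Equation (\ref{eqn-4.b}) gives
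$$|\Pi_Zv_z|\le C\eta|v_z|+O(|z|)\,.$$
We apply Equation (\ref{eqn-4.d}) to $\chi v_z$, where $\chi$ is a cutoff function supported near $x_0$. The two $H^{-1}$ norms are $O(|z|)$, because $v$ and $dv$ are locally in $L^2$. For small $\eta$ we conclude that $\|\chi v_z\|_{L^2}=O(|z|)$. Hence $v$ and $G$ are of class $W^{1,2}_{\rm loc}$, and Lemma \ref{lem-3.1} applies.

The functions $\log|G_j/a_j|$ have mean zero and are bounded in $L^2(B)$. So $\log|G|$ has mean zero. This gives $|G|=1$ if $a=0$, and it gives the bounds on $\mu$ if $a>0$. Finally, a flat metric is smooth in harmonic coordinates.
\end{proof}

\section{The pinching theorem}\label{sect-5}

\subsection{Charts}
Let $(N,h)$ be $\varepsilon$-pinched. A \emph{chart of radius $r$ at $y$} is a local diffeomorphism $\phi:B\rightarrow N$ with $\phi(0)=y$ such that $k:=r^{-2}\phi^*h$ is admissible and has amplitude at most $1$. We do not require $\phi$ to be injective.

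Since $k$ is close to $k_0$, a path starting at $\phi(x)$ of length less than $\frac9{10}(1-|x|)r$ lifts to a path starting at $x$. In particular, $\phi(B_{1/2})$ contains the ball of radius $r/4$ about $y$. A map from a convex set to $N$ lifts through $\phi$ if the images of the segments issuing from one point are this short.

\begin{lemma}\label{lem-5.1}
Let $\phi$ and $\phi'$ be charts at $y$ and $y'$, with radii $r\ge r'$ and with amplitudes $a$ and $a'$. Assume that $\dist(y,y')<r/4$.
\begin{enumerate}
\item We have $a'\le C(r'/r)^{3/2}a$.
\item Along any sequence of such pairs with $\varepsilon_j\rightarrow0$ and $a_j\rightarrow0$, we have $a_j'/a_j-(r_j'/r_j)^2\rightarrow0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $B_{1/8}$ we may write $\phi'=\phi\circ\psi$, where $\psi$ takes values in $B_{3/4}$. Then $\psi^*k=(r'/r)^2k'$. The first derivative of $(r/r')\psi$ is within $C\eta$ of an orthogonal matrix. Its second derivative is bounded by $C\eta$, by the transformation law for the Christoffel symbols. Hence $(r/r')\psi$ is injective and uniformly bi-Lipschitz. Furthermore,
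\begin{equation}\label{eqn-5.a}
|G'|=(r'/r)^2|G|\circ\psi\,.
\end{equation}
We take $L^p$ norms and use Equation (\ref{eqn-4.a}). As $2-m/p=3/2$, Assertion (1) follows.

In Assertion (2), we may assume that $r_j'/r_j$ converges. If the limit is zero, we use Assertion (1). Suppose that it is positive. Since $a_j\rightarrow0$ and $a_j'\rightarrow0$, Lemma \ref{lem-4.2} shows that $|G_j|/a_j$ and $|G_j'|/a_j'$ both tend to $1$ in $L^p_{\rm loc}$. We then use Equation (\ref{eqn-5.a}).
\end{proof}

The curvature of $h$ is continuous and does not vanish. By shrinking harmonic coordinates, we therefore obtain charts of every sufficiently small radius, uniformly for $y$ in a compact set. Lemma \ref{lem-5.1} (1), with $\phi'$ fixed, shows that the radii of the charts at $y$ are bounded above. Let $r(y)$ be the largest $r\in2^{\mathbb{Z}}$ such that there are charts at $y$ of all the radii $r,r/2,r/4,\dots$. Choose a chart of radius $r(y)$ at $y$, and let $a(y)$ be its amplitude.

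\subsection{Reaching the curvature scale}
\begin{lemma}\label{lem-5.2}
There exist $\varepsilon_0>0$ and $\kappa>0$ such that if $(N,h)$ is complete and $\varepsilon_0$-pinched, then $a(y)\ge\kappa$ for all $y\in N$.
\end{lemma}

\begin{proof}
If not, there are complete $\varepsilon_j$-pinched manifolds $(N_j,h_j)$ with $\varepsilon_j\rightarrow0$, and points $y_j$ with $a(y_j)<1/j$. If some point $y$ satisfies
\begin{equation}\label{eqn-5.b}
\dist(y,y_j)\le5r(y_j),\qquad r(y)\le r(y_j)/2,\qquad a(y)<1/j\,,
\end{equation}
then we replace $y_j$ by $y$, and we repeat. The points so obtained stay in a bounded set, on which $r$ has a positive lower bound by completeness. So the process stops, and we may assume that no point satisfies Equation (\ref{eqn-5.b}). We rescale so that $r(y_j)=1$, and we set $a_j:=a(y_j)$. We shall obtain a contradiction by constructing a chart of radius $2$ at $y_j$. We pass to subsequences a finite number of times without comment.

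\smallbreak\noindent\emph{Step 1. If $\dist(y_j',y_j)\le5$, then for large $j$ there are charts of radius $1$ at $y_j'$, with amplitudes $(1+o(1))a_j$.}

We move along minimizing geodesics in $25$ steps of length at most $\frac15$. By induction, we may assume the claim for points $y_j''$ with $\dist(y_j',y_j'')\le\frac15$. If $r(y_j')\le\frac12$ for infinitely many $j$, then Lemma \ref{lem-5.1} (2) gives $a(y_j')\le(\frac14+o(1))a_j$ for these $j$. Then $y_j'$ satisfies Equation (\ref{eqn-5.b}), which is impossible. So $r(y_j')\ge1$ for large $j$, and Lemma \ref{lem-5.1} (2) gives the amplitudes.

By Lemma \ref{lem-4.2}, the metrics in these charts converge to a smooth flat metric. This metric is $C^1$ close to $k_0$, so it has a developing map which is $C^1$ close to the identity. Composing with the inverse of this map, we obtain smooth maps $\phi_j:B_{1/2}\rightarrow N_j$ with $\phi_j(0)=y_j'$ and $\phi_j^*h_j\rightarrow k_0$ in $C^{1,\alpha}$. We call these \emph{flat coordinates} at $y_j'$.

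\smallbreak\noindent\emph{Step 2. Flat coordinates at $y_j$ can be found on a neighborhood of $\bar B_3$.}

Let $D$ be a compact convex set with $\bar B_{1/4}\subset D\subset B_4$. We say that $D$ is \emph{attained} if there are smooth maps $\Psi_j$, from a fixed convex neighborhood $U$ of $D$ to $N_j$, with $\Psi_j(0)=y_j$ and $\Psi_j^*h_j\rightarrow k_0$ in $C^{1,\alpha}$. By Step 1, $\bar B_{1/4}$ is attained.

Suppose that $D$ is attained and let $x\in\partial D$. Let $\phi_j$ be flat coordinates at $\Psi_j(x)$. On the convex set $U\cap B_{1/5}(x)$, we may write $\Psi_j=\phi_j\circ\psi_j$ with $\psi_j(x)=0$. By the transformation law for the Christoffel symbols, the $\psi_j$ converge in $C^{2,\alpha}$ to a Euclidean motion $\psi$. Let $\chi\in C_0^\infty(B_{1/5}(x))$ be equal to $1$ on $B_{1/10}(x)$. Inside $B_{1/5}(x)$, we replace $\Psi_j$ by
$$\phi_j\circ\{\chi\psi+(1-\chi)\psi_j\}\,.$$
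The new maps are defined on $U\cup B_{1/10}(x)$. They are unchanged at $0$, and the pulled back metrics still converge to $k_0$. Thus any compact convex set $D'\subset B_4$ with $D\subset D'\subset D\cup B_{1/10}(x)$ is attained.

Let $\tau:=10^{-5}$. Suppose that $\bar B_\rho\subset D\subset\bar B_{\rho+\tau}$ with $\rho\le3$, and let $|z|=\rho+\tau$. Let $D'$ be the convex hull of $D$ and $z$. If $w\in D'\setminus D$, then the segment from $z$ to $w$ misses $\bar B_\rho$, so its length is at most $2(2\rho\tau+\tau^2)^{1/2}<\frac1{20}$. There is a point of $\partial D$ within $\tau$ of $z$. Hence $D'$ is attained if $D$ is. Adjoining finitely many such points $z$ to $\bar B_\rho$ gives a set which contains $\bar B_{\rho+\tau/2}$. After finitely many steps, $\bar B_3$ is attained.

\smallbreak\noindent\emph{Step 3. There is a chart of radius $2$ at $y_j$ for large $j$.}

We solve the Dirichlet problem for $\Psi_j^*h_j$ on $B_3$, with the coordinate functions as boundary values. By the Schauder estimates, the solutions converge to the coordinate functions in $C^{2,\alpha}$. We center these harmonic coordinates at $0$ and dilate by $2$. This gives local diffeomorphisms $\tilde\phi_j:B_{5/4}\rightarrow N_j$ with $\tilde\phi_j(0)=y_j$. The metrics $\tilde k_j:=\frac14\tilde\phi_j^*h_j$ have harmonic coordinate functions and converge to $k_0$ in $C^{1,\alpha}$.

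It remains to examine the curvature. Near any $x\in\bar B$, we lift $\tilde\phi_j$ through the charts of radius $1$ at $\tilde\phi_j(x)$ which are given by Step 1. The lifts $\psi_j$ converge in $C^2$ to a homothety between the flat limit metrics. We have $\tilde G_j=4\,\Theta_j\cdot(G_j\circ\psi_j)$, where the changes of frame $\Theta_j$ take values in $O(m)$ and converge in $C^1$. Cover $\bar B$ by finitely many such neighborhoods.

By Lemma \ref{lem-4.1}, the mean oscillation of $\tilde u_j$ on balls of small radius $s$ is $O(s^\gamma+\varepsilon_j)$, uniformly in $j$. By Lemma \ref{lem-4.2} and Step 1, $\tilde u_j-(\log4a_j,0)$ converges in $L^1(B)$. The limit is $(0,\tilde G)$, where $\tilde G$ is parallel for $k_0$ and hence constant. The first fact controls the small balls and the second controls the remaining balls, so $[\tilde u_j]_B\rightarrow0$. The amplitude of $\tilde k_j$ is $(4+o(1))a_j$, which tends to zero. Thus $\tilde\phi_j$ is a chart of radius $2$ for large $j$. This contradicts $r(y_j)=1$.
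\end{proof}

\subsection{Proof of Theorem \ref{thm-1.4}}
Fix a smooth embedding $\iota:M\rightarrow\R^\ell$. For small $\varepsilon$, the point of $\Sigma$ nearest to $R_h(y)/|R_h(y)|$ is unique. By (R1), it determines a point $f_0(y)\in M$, which does not depend on the frame at $y$. The map $f_0$ is smooth, but we have no control of its derivative. We regularize it as follows.

Let $\Delta$ be the non-negative Laplacian and let $\Lambda$ be a large constant. Let $F:N\rightarrow\R^\ell$ solve
\begin{equation}\label{eqn-5.c}
\Delta_hF+\Lambda|R_h|F=\Lambda|R_h|\,\iota\circ f_0\,,
\end{equation}
with each component bounded by $\max|\iota|$. If $N$ is closed, then $F$ exists because the operator is invertible. Otherwise, we take a limit of solutions with zero boundary values on an exhaustion. In both cases the bound follows from the maximum principle. Equation (\ref{eqn-5.c}) is unchanged if $h$ is multiplied by a constant.

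We claim that there are positive constants $c_0,c_1,C_1$ with the following property. If $\Lambda$ is large and if $\varepsilon$ is sufficiently small in terms of $\Lambda$, then for each $y\in N$ there are $P\in M$, $c\in[c_0,c_1]$, and a linear isometry $I:T_yN\rightarrow T_PM$ such that
\begin{equation}\label{eqn-5.d}
|F(y)-\iota(P)|+|r(y)\,dF_y-c\,d\iota\circ I|\le C_1\Lambda^{-1/2}\,.
\end{equation}

It suffices to fix $\Lambda$, to consider any sequence $(N_j,h_j,y_j)$ with $\varepsilon_j\rightarrow0$, and to verify Equation (\ref{eqn-5.d}) along a subsequence. Let $\phi_j$ be the chosen charts at $y_j$. By Lemma \ref{lem-5.2} and Lemma \ref{lem-4.2}, they have a limit with $\kappa\le a\le1$. Lemma \ref{lem-3.1} provides $f_\infty:B\rightarrow M$ with $f_\infty^*g=c^2k$, where $c=(a\mu)^{1/2}$ lies in a fixed interval $[c_0,c_1]$. Furthermore,
$$f_0\circ\phi_j\rightarrow f_\infty\text{ almost everywhere}\quad\text{and}\quad|G_j|\rightarrow c^2|R_g|\circ f_\infty\text{ in }L^p_{\rm loc}\,.$$
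By Equation (\ref{eqn-5.c}), the maps $F_j\circ\phi_j$ are bounded in $W^{2,p}_{\rm loc}$. So a subsequence converges in $C^1_{\rm loc}$ to a weak solution $F_\infty$ of the limiting equation.

Let $P:=f_\infty(0)$. There is a radius $\rho>0$, depending only on $(M,g)$, such that $f_\infty$ has a local inverse on the closed geodesic ball $D$ of radius $\rho$ about $P$. The function $v:=F_\infty\circ f_\infty^{-1}-\iota$ satisfies
$$\Delta_gv+\Lambda|R_g|v=-\Delta_g\iota\quad\text{and}\quad|v|\le C\quad\text{on}\quad D\,.$$
Let $\zeta\ge0$ be a cutoff function which vanishes on the ball of radius $\rho/2$ and equals $1$ near $\partial D$. Since $\min|R_g|>0$, the function $C\zeta+C'/\Lambda$ is a barrier for the components of $\pm v$, where $C'$ is independent of $\Lambda$. On the ball of radius $\rho/2$ we therefore have $|v|\le C/\Lambda$, and hence also $|\Delta_gv|\le C$. The interior gradient estimate on the ball of radius $\Lambda^{-1/2}$ then gives $|dv(P)|\le C\Lambda^{-1/2}$. As the convergence is $C^1$, the claim follows.

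We now fix $\Lambda$ large and then $\varepsilon$ small. Let $f:N\rightarrow M$ be the composition of $F$ with nearest point projection onto $\iota(M)$. By Equation (\ref{eqn-5.d}), $r(y)\,df_y$ is as close as we wish to $c$ times an isometry. So $f$ is a local diffeomorphism with the required bound on its distortion, and $f^*g\ge\frac12c_0^2\,r(y)^{-2}h$ at $y$.

Finally, suppose that $\dist(y,y')<r(y)/4$. If $r(y')\ge r(y)$, then Lemma \ref{lem-5.1} (1) gives $\kappa\le C\{r(y)/r(y')\}^{3/2}$. So in all cases $r(y')\le Cr(y)$. Consequently, a ball about $y$ for the metric $f^*g$, of a radius which is independent of $y$, lies in the $h$-ball of radius $r(y)/4$ and is relatively compact. Thus $f^*g$ is complete. A local isometry from a complete manifold to a connected manifold is a covering map.\hfill\qed

\section{Scalar inequalities}\label{sect-6}

\subsection{Proof of Theorem \ref{thm-1.1}}
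We use Theorem \ref{thm-1.2} to choose a regular metric $g$, and we take $\varepsilon$ from Theorem \ref{thm-1.4} with $\delta=1$. On the unit sphere of $\A$, the function $\varepsilon/2-\dist(\cdot,\Sigma)$ is invariant under $O(m)$ and under $R\mapsto-R$. We approximate it by a polynomial with error less than $\varepsilon/4$, and we average over these symmetries. The result is an even invariant polynomial. Multiplying its homogeneous parts by powers of $|R|^2$ makes it homogeneous of positive degree, without changing it on the unit sphere.

By Weyl's theorem on the invariants of the orthogonal group \cite{W46}, this polynomial is a linear combination of complete contractions. We perturb the coefficients to be rational and then clear denominators. This produces an algebraic invariant $Q$ which is positive on $\Z$, and such that every metric with $Q>0$ is $\varepsilon$-pinched.

By Theorem \ref{thm-1.4}, Assertion (1) implies Assertion (2). Conversely, the lift of $g$ to any covering space is complete and satisfies $Q>0$.\hfill\qed

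\subsection{Proof of Theorem \ref{thm-1.5}}
We consider triples $(q,k,Q)$, where $q$ is a rational polynomial on $\R^{m+1}$, $k$ is a symmetric matrix of rational polynomials, and $Q$ is an algebraic invariant. Let $M_q$ be the zero set of $q$ in the closed unit ball. We say that the triple is \emph{good} if:
\begin{enumerate}
\item $M_q$ is non-empty and connected, it misses the unit sphere, and $dq\ne0$ on $M_q$.
\item $k$ restricts to a Riemannian metric on $M_q$ which satisfies $Q>0$.
\end{enumerate}
By quantifier elimination and the effective triangulation of semi-algebraic sets \cite{BPR06}, one can decide whether a triple is good. If it is, one can compute a presentation of $\pi_1(M_q)$.

If a triple is good and $Q\in\mathcal{T}$, then $\pi_1(M_q)$ is infinite. Conversely, let $\Gamma$ be an infinite finitely presented group. The boundary of a smooth regular neighborhood of a presentation $2$-complex in $\R^{m+1}$ has fundamental group $\Gamma$. By polynomial approximation, it is diffeomorphic to some $M_q$ satisfying (1). Let $Q$ be the invariant given by Theorem \ref{thm-1.1} for $M_q$. Any closed manifold with $Q>0$ is a finite covering of $M_q$, so $Q\in\mathcal{T}$. The inequality $Q>0$ is open in the $C^2$ topology, so a second approximation yields a good triple $(q,k,Q)$.

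Suppose that $\mathcal{T}$ were recursively enumerable. We could then list the good triples with $Q\in\mathcal{T}$ and apply Tietze transformations. This would enumerate all finite presentations of infinite groups. The finite presentations of finite groups can be enumerated in the same way, starting from multiplication tables. Finiteness of a finitely presented group would therefore be decidable. This contradicts the theorem of Adian and Rabin \cite{R58}.\hfill\qed

\end{document}
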